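\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Convex cocompact subgroups of rank one lattices need not be separable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every arithmetic lattice of simplest type in $\PU(n,1)$, and every lattice in $\PSp(n,1)$ or $F_4^{(-20)}$ ($n\geq 2$), has a convex cocompact subgroup that is not separable, and one of infinite index that maps onto every finite quotient of the lattice.
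\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
A subgroup $S$ of a finitely generated residually finite group $\Gamma$ is {\em separable} if $\Gamma\cap\overline{S}=S$, where the bar denotes closure in the profinite completion $\widehat{\Gamma}$. Suppose that $\Gamma$ is a lattice in the isometry group of a rank one symmetric space $\X$. A finitely generated subgroup is {\em convex cocompact} if its orbit maps to $\X$ are quasi-isometric embeddings, and $\Gamma$ is {\em GFERF} if all its geometrically finite subgroups, and so all its convex cocompact subgroups, are separable. In real hyperbolic space GFERF is known for surface groups \cite{Sc}, for closed $3$-manifold groups \cite{Ag}, and for arithmetic lattices of simplest type in every dimension \cite{BHW}. Non-separable finitely generated subgroups do occur in higher dimensions \cite{Sun}, but they are geometrically infinite.

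In complex, quaternionic and octonionic hyperbolic space, stabilizers of totally geodesic subspaces are still separable (see \cite{Lo1}, \cite{Be}). To our knowledge, however, the question of whether a lattice is GFERF has not been decided for any lattice there. We answer it for all quaternionic and octonionic lattices, and for the complex ones defined by Hermitian forms over number fields.

\begin{theorem}
\label{main}
Let $n\geq 2$. Let $\Gamma$ be an arithmetic lattice of simplest type in $\PU(n,1)$, or any lattice in $\PSp(n,1)$ or $F_4^{(-20)}$. Then $\Gamma$ has convex cocompact subgroups $S$ and $T$ such that:
\begin{enumerate}
\item $S$ is a free product of three closed surface groups;
\item $S$ is not separable, and indeed $\overline{S}$ contains an element $t\in\Gamma$ of infinite order with $\langle S,t\rangle=S*\langle t\rangle$;
\item $T$ has infinite index in $\Gamma$ and maps onto every finite quotient of $\Gamma$.
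\end{enumerate}
\end{theorem}

Part (3) says that $T$ is not {\em engulfed} in the sense of Long \cite{Lo2}: it lies in no proper subgroup of finite index. A cocompact lattice is a hyperbolic group whose quasiconvex subgroups are the convex cocompact ones, so we obtain the following.

\begin{corollary}
\label{notGFERF}
None of the lattices in Theorem \ref{main} is GFERF. The cocompact ones are linear hyperbolic groups with non-separable quasiconvex subgroups.
\end{corollary}

\noindent Two comments relate these statements to earlier work.

\begin{enumerate}
\item There were conditional answers in both directions. Agol, Groves and Manning \cite{AGM} proved that if all hyperbolic groups are residually finite, then all their quasiconvex subgroups are separable. That hypothesis was recently refuted in \cite{OA}, by a group which is not residually finite and hence is not linear. We do not use this example; rather, Corollary \ref{notGFERF} and \cite{AGM} give another proof that such groups exist. In the other direction, if a lattice in $\PSp(n,1)$ has the Congruence Subgroup Property, then its Zariski dense subgroups of infinite index are not separable, by strong approximation \cite{We}. Theorem \ref{main} needs no such hypothesis.

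\item The method starts from the work of Cheetham-West, Lubotzky, Reid and Spitler on Property FA \cite{CLRS}, which follows Aka \cite{Aka}. They compare lattices in two algebraic groups that agree at every place visible to the profinite completion, and have different geometry at the remaining places. We do the same with two unitary groups. A certain triangle of complex lines exists for one of them and is forbidden by the signature for the other, yet it survives in their common profinite completion. In \cite{Aka} and \cite{CLRS} the completions are identified by the Congruence Subgroup Property, which fails for our unitary groups. We use Galois conjugation of varieties instead, as in Serre \cite{Se} and Milne--Suh \cite{MS}. Stover \cite{St} used it to show that lattices in $\PU(n,1)$ need not be profinitely rigid. Applying a Galois automorphism to a contractible polygon is also how the pentagon relation for the Galois action on braid groups is obtained \cite{Ih}.
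\end{enumerate}

Each free factor of $S$ acts cocompactly on a totally geodesic hyperbolic plane; we call such a subgroup {\em Fuchsian}. The proof shows that separability already fails for the product of the three factors. This should be compared with Minasyan's theorem \cite{Mi} that products of quasiconvex subgroups are separable in a GFERF hyperbolic group.

\begin{corollary}
\label{product}
Every lattice in Theorem \ref{main} has Fuchsian subgroups $\Lambda_1,\Lambda_2,\Lambda_3$ such that the set $\Lambda_1\Lambda_2\Lambda_3$ is not closed in the profinite topology.
\end{corollary}

Our argument needs totally geodesic complex curves, and it leaves the question open for complex hyperbolic lattices that have none (see \S\ref{final}).

\section{The groups}
\label{groups}
Let $F$ be a totally real number field with an embedding $\iota:F\to\R$, and let $E$ be a totally imaginary quadratic extension of $F$. Let $V$ be a Hermitian space over $E$ that has signature $(n,1)$ at $\iota$ and is definite at the other real places. A lattice in $\PU(n,1)$ is {\em arithmetic of simplest type} if, up to conjugacy, it is commensurable with the image of an arithmetic subgroup of some such $\SU(V)$. For $n\geq 2$ it is cocompact exactly when $F\neq\Q$. We first reduce to $n=2$, writing $\B$ for the complex hyperbolic plane.

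\begin{lemma}
\label{reduce}
Let $\Gamma$ be as in Theorem \ref{main}. There are a space $V$ as above with $n=2$, a torsion-free arithmetic subgroup $\Gamma_0$ of $\SU(V)$, an embedding $\Gamma_0\to\Gamma$, and an equivariant totally geodesic embedding $\B\to\X$.
\end{lemma}

\begin{proof}
Lattices in $\PSp(n,1)$ and $F_4^{(-20)}$ are arithmetic \cite{Co}, \cite{GS}. So in every case $\Gamma$ comes from an absolutely almost simple group $G$ over a totally real field $F$, which is compact at all real places but one, $\iota$. It is enough to find an $F$-homomorphism $\SU(V)\to G$ with finite kernel. A small enough arithmetic subgroup of $\SU(V)$ then embeds in $\Gamma$, and the Karpelevich--Mostow theorem gives the totally geodesic embedding.

In the complex case, diagonalize the Hermitian form and let $V$ be spanned by three basis vectors, including the one that is negative at $\iota$. In the quaternionic case $G$ is the unitary group of a Hermitian form over a totally definite quaternion algebra \cite[Chapter 2.3]{PR}. This form is diagonalizable with entries in $F$. Take a quadratic subfield $E$ of the algebra, and the $E$-span of three basis vectors chosen in the same way. In the last case $G$ is the automorphism group of an Albert algebra. Over a number field this is an algebra of $3\times3$ matrices over an octonion algebra, Hermitian with respect to a diagonal form $\langle a_1,a_2,a_3\rangle$. Here the octonion algebra is totally definite and the form is indefinite only at $\iota$. For a quadratic subfield $E$ of the octonion algebra, the special unitary group of $\langle a_1,a_2,a_3\rangle$ over $E$ acts non-trivially on the Albert algebra (see \cite[Chapter IX]{KMRT}).
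\end{proof}

Fix $V$ and $\Gamma_0$, and put $X=\Gamma_0\backslash\B$. This is a smooth quasi-projective surface with fundamental group $\Gamma_0$.

\subsection{\'Etale paths and triangles}
\label{paths}
Let $a,b$ be points of a connected complex variety $W$. An {\em \'etale path} from $a$ to $b$ assigns to each finite covering $W'\to W$ a bijection from the fibre over $a$ to the fibre over $b$, naturally in $W'$. \'Etale paths can be composed, which we do from left to right, and pushed forward by morphisms. The \'etale loops at $a$ form the group $\widehat{\pi_1(W,a)}$. An ordinary path $\beta$ from $a$ to $b$ defines an \'etale path by path lifting, and we call such \'etale paths {\em topological}. Every \'etale path from $a$ to $b$ has the form $\alpha\beta$ with $\alpha\in\widehat{\pi_1(W,a)}$.

For $\sigma\in\Aut(\C)$, let $W^\sigma$ be the variety obtained by applying $\sigma$ to the equations of $W$. By the Riemann Existence Theorem, $W'\mapsto W'^\sigma$ is an equivalence between the finite coverings of $W$ and of $W^\sigma$ \cite[Expos\'es V and XII]{SGA}. Hence $\sigma$ induces a bijection $\e\mapsto\sigma(\e)$ on \'etale paths, compatible with composition and with morphisms. It need not preserve topological paths.

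We view $\B$ as the set of negative lines in $\C^{2,1}$. A positive vector $v$ determines the {\em complex line} $L_v\subset\B$ of points orthogonal to $v$, and the reflection $r_v$ that negates $v$ and fixes $v^\perp$. Put
\[
\kappa(v,w)=\frac{\langle v,w\rangle\langle w,v\rangle}{\langle v,v\rangle\langle w,w\rangle}=\frac{1+\tr(r_vr_w)}{4}.
\]
We also write this as $\kappa(L_v,L_w)$. Distinct lines $L_v,L_w$ meet exactly when $\kappa(v,w)<1$. In that case $\kappa(v,w)=\tr(PP')$, where $P$ and $P'$ are the orthogonal projections of the tangent space at the common point onto the two tangent lines.

A {\em geodesic curve} in a smooth quotient $Y$ of $\B$ is a holomorphic, totally geodesic immersion $\phi:C\to Y$ of a compact Riemann surface. Thus $C$ is a quotient of a complex line and has genus at least $2$.

\begin{definition}
\label{triangle}
An {\em \'etale triangle} in $Y$ consists of geodesic curves $\phi_i:C_i\to Y$, points $p_i,q_i\in C_i$, and \'etale paths $\e_i$ in $C_i$ from $p_i$ to $q_i$, for $i\in\mathbb{Z}/3$, such that:
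\begin{enumerate}
\item $\phi_i(q_i)=\phi_{i+1}(p_{i+1})$, and the two branches have distinct tangent lines at this point;
\item $\phi_1(\e_1)\,\phi_2(\e_2)\,\phi_3(\e_3)=1$ in $\widehat{\pi_1(Y)}$.
\end{enumerate}
Its {\em angle invariants} are the numbers $\tr(PP')$ at the three vertices. It is {\em exotic} if none of the $\e_i$ is topological.
\end{definition}

Call a triple of positive vectors $v_1,v_2,v_3\in\C^{2,1}$ {\em triangular} if they are linearly independent and $\kappa(v_i,v_j)<1$ for $i\neq j$. This is an open condition. It holds for the vectors polar to the lines joining three points of $\B$ that are not on one complex line.

Suppose that the triple is triangular and that the stabilizer of each $L_{v_i}$ in $\pi_1(Y)$ acts cocompactly on $L_{v_i}$. The three lines meet in three distinct points, which we join by geodesic segments $\beta_i\subset L_{v_i}$. Let $C_i$ be the quotient of $L_{v_i}$ by a finite index subgroup of its stabilizer. By residual finiteness we can choose this subgroup so that the endpoints $p_i,q_i$ of $\beta_i$ stay distinct in $C_i$. Since $\B$ is simply connected, the $\beta_i$ define an \'etale triangle in $Y$, which we call a {\em genuine} triangle. Its angle invariants are the $\kappa(v_i,v_{i+1})$.

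The rest of this section proves the following.

\begin{proposition}
\label{exotic}
The surface $X$ contains an exotic triangle.
\end{proposition}

\subsection{The second lattice}
\label{second}
Assume that $F\neq\Q$, so that $X$ is projective. Choose $\sigma\in\Aut(\C)$ with $\iota':=\sigma\circ\iota\neq\iota$, and put $Y=X^\sigma$ and $\tau=\sigma^{-1}$.

We use the description of conjugates of connected Shimura varieties due to Kazhdan, Borovoi and Milne \cite[Theorem 1.3]{MS}. Let $H$ be a simply connected, absolutely almost simple $F$-group with Hermitian symmetric space, and let $W$ be the quotient of that space by a torsion-free congruence subgroup. Then $W^\sigma$ is an arithmetic quotient of the symmetric space of an $F$-group $H'$. The group $H'$ is isomorphic to $H$ at every finite place, and its real form at $\sigma\circ j$ is that of $H$ at $j$, for each $j:F\to\R$.

Take $H=\SU(V)$. Then $H'$ is the special unitary group of a central simple algebra of degree $3$ over a quadratic extension of $F$. Since $H'$ and $H$ agree at the finite places, this extension is $E$ and the algebra splits at every place. So $H'=\SU(V')$ for a three-dimensional Hermitian space $V'$ over $E$, which we may take to have signature $(2,1)$ at $\iota'$ and which is definite at $\iota$. The surface $X$ shares a finite cover with a congruence quotient, and this relation is preserved by $\sigma$. Hence $Y=\Delta\backslash\B$, where $\Delta$ is commensurable with the image of an arithmetic subgroup of $\SU(V')$. By \S\ref{paths}, $\widehat{\Delta}\cong\widehat{\Gamma}_0$.

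\begin{lemma}
\label{transfer}
Let $v_1,v_2,v_3\in V'$ be triangular at $\iota'$. Then $\tau$ carries an associated genuine triangle in $Y$ to an \'etale triangle in $X$ with angle invariants $\iota(\kappa(v_i,v_{i+1}))$.
\end{lemma}

\begin{proof}
Here $\kappa(v_i,v_{i+1})$ is an element of $F$. The stabilizer of each $L_{v_i}$ is cocompact because $v_i^\perp$ is anisotropic, so the genuine triangle exists. Its conjugate satisfies (1) and (2) of Definition \ref{triangle}, as these are algebraic conditions. We must check that the conjugate curves are totally geodesic, and compute the angles.

Fix $i$. The reflection $r=r_{v_i}$ is defined over $F$, so it normalizes the finite index subgroup $\Delta_1=\Delta\cap r\Delta r$ of $\Delta$. It induces an involution $\rho$ of $Y_1=\Delta_1\backslash\B$. A finite cover of $C_i$ immerses in the fixed locus of $\rho$. Along it $d\rho=2P-1$, where $P$ is the orthogonal projection onto its tangent line.

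Now $Y_1^\tau$ is a finite cover of $X$, so it is a quotient of $\B$, and the holomorphic involution $\rho^\tau$ is an isometry. Its fixed locus is therefore totally geodesic, and the eigenlines of $d\rho^\tau$ are orthogonal. It follows that $C_i^\tau\to X$ is a geodesic curve. It also follows that the $\tau$-semilinear bijections between tangent spaces of $Y$ and of $X$ carry the orthogonal projection attached to $C_i$ to the one attached to $C_i^\tau$. So the angle invariant $\tr(PP')=\iota'(\kappa(v_i,v_{i+1}))$ is carried to $\tau\iota'(\kappa(v_i,v_{i+1}))=\iota(\kappa(v_i,v_{i+1}))$.
\end{proof}

\begin{lemma}
\label{signature}
An \'etale triangle in $X$ whose angle invariants are all less than $1/4$ is exotic.
\end{lemma}

\begin{proof}
Suppose not. By cyclic symmetry we may assume that $\e_2$ is topological. Take $x=\phi_1(p_1)=\phi_3(q_3)$ as base point, with a lift $\tilde x\in\B$. Let $L_1$ and $L_3$ be the complex lines through $\tilde x$ that cover the two branches at $x$, and let $r_1,r_3$ be their reflections. The images $A_1$ of $\pi_1(C_1,p_1)$ and $A_3$ of $\pi_1(C_3,q_3)$ in $\Gamma_0$ centralize $r_1$ and $r_3$ respectively.

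For $i=1,3$ choose a topological path $\beta_i$ in $C_i$ from $p_i$ to $q_i$, and put
\[
g=\phi_1(\beta_1)\,\phi_2(\e_2)\,\phi_3(\beta_3)\in\Gamma_0 .
\]
We have $\e_1=\alpha_1\beta_1$ and $\e_3=\beta_3\alpha_3$ for \'etale loops $\alpha_1$ at $p_1$ and $\alpha_3$ at $q_3$. So condition (2) gives $g\in\overline{A}_1\overline{A}_3$.

The function $f(\gamma)=\tr(r_1\gamma r_3\gamma^{-1})$ on $\Gamma_0$ is constant on $A_1A_3$. Let $R\subset\C$ be a finitely generated ring containing the matrix entries of $\Gamma_0$, $r_1$ and $r_3$. The residue fields of $R$ are finite, so modulo any maximal ideal $f$ factors through a finite quotient of $\Gamma_0$. Thus $f(g)-f(1)$ lies in every maximal ideal of $R$, and is zero. This says that $\kappa(L_1,gL_3)=\kappa(L_1,L_3)<1/4$.

The lift of the loop $g$ starting at $\tilde x$ runs in $L_1$, then in a complex line $L_2$, and then in $gL_3$. The numbers $\kappa(L_1,L_2)$ and $\kappa(L_2,gL_3)$ are the other two angle invariants. Hence the unit vectors polar to $L_1$, $L_2$ and $gL_3$ have pairwise inner products of modulus less than $1/2$. Their Gram matrix is strictly diagonally dominant, and so positive definite. This is impossible in $\C^{2,1}$.
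\end{proof}

Since $V'$ is definite at $\iota$, it has an orthogonal basis there. By weak approximation at the two places $\iota'\neq\iota$, there are $v_1,v_2,v_3\in V'$ that are triangular at $\iota'$ and satisfy $\iota(\kappa(v_i,v_j))<1/4$ for $i\neq j$. Lemmas \ref{transfer} and \ref{signature} now prove Proposition \ref{exotic} when $F\neq\Q$.

\subsection{Lattices defined over $\Q$}
\label{overQ}
When $F=\Q$ there is no second real place, and we compare $X$ with itself.

We first find a genuine triangle in $X$. Let $p$ be a prime that is inert in $E$. The space $V\otimes\Q_p$ is isotropic, so it represents every element of $\Q_p$. The vectors $v$ in it for which $-\langle v,v\rangle\det V$ is non-zero and not a norm from $E\otimes\Q_p$ therefore form a non-empty open set. For these vectors $v^\perp$ is anisotropic. By weak approximation at $p$ and $\infty$, there is a triangular triple in $V$ with every $v_i^\perp$ anisotropic. The stabilizers of the $L_{v_i}$ are then cocompact, as required.

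The next lemma finishes the proof of Proposition \ref{exotic}. It rests on Grothendieck's argument that distinct rational points of a curve give non-conjugate Galois sections (see \cite{Stix}).

\begin{lemma}
\label{generic}
If $X$ contains a genuine triangle, then it contains an exotic one.
\end{lemma}

\begin{proof}
Let $k\subset\C$ be a finitely generated field over which $X$, the curves $C_i$, the maps $\phi_i$ and the points $p_i\neq q_i$ are all defined. Finite covers of these varieties are defined over $\bar k$. So the action of $\Aut(\C/k)$ on \'etale paths between the given points factors through a continuous action of $\mathcal{G}=\mathrm{Gal}(\bar k/k)$. For every $\sigma\in\mathcal{G}$ the paths $\sigma(\beta_i)$ form an \'etale triangle on the same curves.

Let $\mathcal{G}_i$ be the stabilizer of $\beta_i$, a closed subgroup. Suppose that it is open, with fixed field $k'$. Embed $C_i$ in its Jacobian $J$ by $c\mapsto[c-p_i]$, and pull back multiplication by an integer $m\geq1$ to get a finite cover of $C_i$ defined over $k'$. Its fibre over $p_i$ contains the $k'$-point $0$. The path $\beta_i$ sends $0$ to a point $z\in J$ with $mz=[q_i-p_i]$, and $z$ is fixed by $\mathcal{G}_i$ because $0$ and $\beta_i$ are. Thus $[q_i-p_i]\in mJ(k')$ for all $m$. The group $J(k')$ is finitely generated by the Mordell--Weil--N\'eron theorem \cite{LN}, so $[q_i-p_i]=0$. As $C_i$ has positive genus, this contradicts $p_i\neq q_i$.

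So $\mathcal{G}_i$ has empty interior. There are only countably many topological paths from $p_i$ to $q_i$, so the set of $\sigma$ for which $\sigma(\beta_i)$ is topological is a countable union of cosets of $\mathcal{G}_i$. By Baire's theorem some $\sigma$ avoids these sets for $i=1,2,3$.
\end{proof}

\section{Completing the proof of Theorem \ref{main}}
\label{finish}
The geometry in this section is a standard ping-pong argument (compare \cite{Gi}). Write $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. Choose $\delta$ so that $(y|z)_x\geq\min\{(y|w)_x,(w|z)_x\}-\delta$ holds in both $\B$ and $\X$.

\begin{lemma}
\label{broken}
Let $K\geq0$, and let $x_0,\dots,x_m$ be points of $\B$ or $\X$ such that $(x_{i-1}|x_{i+1})_{x_i}\leq K$ and $d(x_{i-1},x_i)>4(K+\delta)$ for all relevant $i$. Then $d(x_0,x_m)\geq\frac12\sum_i d(x_{i-1},x_i)$.
\end{lemma}

\begin{proof}
We show by induction that $(x_0|x_{i+1})_{x_i}\leq K+\delta$. This holds for $i=1$. If it holds for $i-1$, then
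\[
(x_0|x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>K+\delta .
\]
Since $(x_{i-1}|x_{i+1})_{x_i}\leq K$, hyperbolicity gives the bound for $i$. Each step therefore increases the distance from $x_0$ by at least $d(x_i,x_{i+1})-2(K+\delta)$, which is more than half its length.
\end{proof}

\subsection{The subgroup $S$}
Fix an exotic triangle in $X$. At each vertex the two tangent lines meet only in $0$. So there is $\theta>0$ such that non-zero vectors tangent to different branches at a vertex make an angle of at least $\theta$. As $\B$ has curvature bounded above by a negative constant, there is $K$ such that $(y|z)_x\leq K$ whenever $[x,y]$ and $[x,z]$ make an angle of at least $\theta$. Put $\ell=4(K+\delta)$.

In $C_i$ there are only finitely many geodesic segments of length at most $\ell$ with endpoints in $\{p_i,q_i\}$. The group $\pi_1(C_i)$ is residually finite and $\e_i$ is not topological. Hence there is a finite connected Galois cover $C_i'\to C_i$ in which:
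\begin{itemize}
\item no non-constant geodesic loop at $p_i$ or $q_i$ of length at most $\ell$ has a closed lift;
\item every geodesic segment from $p_i$ to $q_i$ of length at most $\ell$ (constant or not) acts on fibres differently from $\e_i$.
\end{itemize}
Since the cover is Galois, two paths that act differently on the fibre do so at every point of it. Choose $p_i'\in C_i'$ above $p_i$, and let $q_i'$ be its image under $\e_i$. Then $p_i'\neq q_i'$, and every non-constant geodesic segment in $C_i'$ with endpoints in $\{p_i',q_i'\}$ is longer than $\ell$. Finite covers of $C_i'$ are also finite covers of $C_i$, so $\e_i$ lifts to an \'etale path $\e_i'$ in $C_i'$ from $p_i'$ to $q_i'$.

Let $Z$ be the union of the three curves $C_i'$, with $q_i'$ glued to $p_{i+1}'$ for each $i\in\mathbb{Z}/3$. The $\phi_i$ define a map $\phi:Z\to X$. Choose topological paths $\beta_i$ in $C_i'$ from $p_i'$ to $q_i'$. By van Kampen's theorem
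\[
\pi_1(Z,p_1')=\Lambda_1*\Lambda_2*\Lambda_3*\langle t\rangle ,
\]
where $t=\beta_1\beta_2\beta_3$ has infinite order, and $\Lambda_i$ is $\pi_1(C_i',p_i')$ moved to the base point along $\beta_1\cdots\beta_{i-1}$.

\begin{lemma}
\label{inject}
The map $\phi_*:\pi_1(Z)\to\Gamma_0$ is injective, with convex cocompact image.
\end{lemma}

\begin{proof}
The universal cover $\widetilde Z$ is a tree of hyperbolic planes, joined in pairs at the lifts of the three gluing points, which we call nodes. The shortest path between two distinct nodes is a concatenation of geodesic segments. Each segment joins two distinct nodes in one plane, and consecutive segments lie in different planes. A lift $\widetilde Z\to\B$ of $\phi$ sends this path to a broken geodesic whose segments are longer than $\ell$ and whose angles are at least $\theta$. By Lemma \ref{broken}, the lift shrinks distances between nodes by a factor of at most $2$. Since $\pi_1(Z)$ acts freely, properly and cocompactly on $\widetilde Z$ and preserves the nodes, both assertions follow.
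\end{proof}

We now regard $S'=\pi_1(Z)$ as a subgroup of $\Gamma_0$, and put $S=\Lambda_1*\Lambda_2*\Lambda_3$. A free factor is undistorted, so $S$ is convex cocompact too.

Write $\e_i'=\alpha_i\beta_i$ with $\alpha_i\in\widehat{\pi_1(C_i',p_i')}$. Suppressing $\phi$, condition (2) of Definition \ref{triangle} reads
\[
1=\alpha_1\beta_1\,\alpha_2\beta_2\,\alpha_3\beta_3
=\alpha_1\cdot\beta_1\alpha_2\beta_1^{-1}\cdot(\beta_1\beta_2)\alpha_3(\beta_1\beta_2)^{-1}\cdot t
\]
in $\widehat{\Gamma}_0$. Hence
\begin{equation}
\label{closure}
t^{-1}\in\overline{\Lambda}_1\,\overline{\Lambda}_2\,\overline{\Lambda}_3\subset\overline{S},
\end{equation}
whereas $t\notin S$ by Lemma \ref{inject}. The inclusion $\Gamma_0\to\Gamma$ induces a continuous map of profinite completions, so \eqref{closure} also holds in $\widehat\Gamma$. Since $\B$ is totally geodesic in $\X$, the groups $S$ and $S'$ are convex cocompact in $\Gamma$. This proves parts (1) and (2) of Theorem \ref{main}, and Corollary \ref{product}.

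\subsection{The subgroup $T$}
As in \cite{Lo2}, we enlarge $S$ by elements that carry hidden generators of $\Gamma$. Let $h_1,\dots,h_\nu$ generate $\Gamma$ and fix $o\in\X$. Let $\partial S\subsetneq\partial S'$ be the limit sets of $S$ and $S'$, and put $\Omega=\partial\X\setminus\partial S$. The group $S$ acts freely and properly discontinuously on $\X\cup\Omega$.

The set $\partial S'$ has no isolated points, and the pairs $(a^+,a^-)$ of attracting and repelling fixed points of loxodromic elements $a\in S'$ are dense in $\partial S'\times\partial S'$. So we can choose loxodromic elements $a_j,b_j\in S'$, for $1\leq j\leq\nu$, such that $h_jb_j^+\neq a_j^-$ and the $2\nu$ points $a_j^+,b_j^-$ lie in distinct $S$-orbits in $\Omega$. Choose compact neighbourhoods $U_j^+$ of $a_j^+$ and $U_j^-$ of $b_j^-$ in $\X\cup\Omega$, so small that all their $S$-translates are pairwise disjoint and miss the orbit $So$. Put
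\[
u_j=a_j^N\,h_j\,b_j^N ,\qquad T=\langle S,u_1,\dots,u_\nu\rangle .
\]
For large $N$, $u_j$ maps the complement of $U_j^-$ into $U_j^+$, and so $u_j^{-1}$ maps the complement of $U_j^+$ into $U_j^-$. Also $d(o,u_jo)\to\infty$ as $N\to\infty$.

\begin{lemma}
\label{T}
For large $N$, the group $T$ is convex cocompact, and is the free product of $S$ and a free group on $u_1,\dots,u_\nu$.
\end{lemma}

\begin{proof}
For a letter $w=u_j^{\pm1}$ put $U(w)=U_j^\pm$, so that $wSo\subset U(w)$. The compact set $U(w)$ misses the closure of the union of $So$ and all translates $sU(w')$ with $(s,w')\neq(1,w)$, because taking this closure adds only points of $\partial S$. So there is $K'$, independent of $N$, such that $(x|y)_o\leq K'$ for all $x,y\in\X$ with $x$ in some $U(w)$ and $y$ in the corresponding union. Applying this twice gives, for $s,s'\in S$,
\begin{equation}
\label{step}
d(o,sws'o)\geq d(o,so)+d(o,wo)+d(o,s'o)-4K' .
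\end{equation}
Take $N$ so large that $d(o,wo)-4K'>4(K'+\delta)+1$ for every letter $w$.

An element $g\notin S$ of the abstract free product can be written $g=g_1\cdots g_m$, with $g_i=s_iw_i$ for $i<m$ and $g_m=s_mw_ms_{m+1}$. Here $s_i\in S$, the $w_i$ are letters, and $(s_{i+1},w_{i+1})\neq(1,w_i^{-1})$ for $i<m$. Then $g_i^{-1}o\in U(w_i^{-1})$ and $g_{i+1}o\in s_{i+1}U(w_{i+1})$, so $(g_i^{-1}o|g_{i+1}o)_o\leq K'$. By \eqref{step}, Lemma \ref{broken} applies to the points $x_i=g_1\cdots g_io$ and gives
\[
d(o,go)\geq\tfrac12\Bigl(m+\sum_{i=1}^{m+1}d(o,s_io)\Bigr).
\]
In particular $g$ is non-trivial in $\Gamma$. As $S$ is convex cocompact, the word length of $g$ is bounded by a linear function of $d(o,go)$.
\end{proof}

By Lemma \ref{T}, $T$ has cohomological dimension $2$. A torsion-free subgroup of finite index in $\Gamma$ has cohomological dimension at least $3$, so $T$ has infinite index. Finally, $\overline{T}$ contains $\overline{S}$, which contains $S'$ by \eqref{closure}. So $\overline{T}$ contains $a_j$, $b_j$ and $u_j$, and hence $h_j$, for every $j$. Thus $\overline{T}=\widehat{\Gamma}$, which is part (3) of Theorem \ref{main}. \qed

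\section{Final remarks}
\label{final}
In \S\ref{second} the obstruction is explicit: any $\sigma$ that moves $\iota$ will do, and an exotic triangle is recognized from its angles. Lemma \ref{generic} gives no control over $\sigma$, but it uses neither arithmeticity nor the number of sides. It therefore gives a second proof in the cocompact case. It also applies, together with \S\ref{finish}, to any smooth quasi-projective ball quotient containing a genuine polygon of geodesic curves, with one free factor of $S$ for each side.

A separable Zariski dense subgroup of infinite index in a lattice in $\PSp(n,1)$ would show that the lattice does not have the Congruence Subgroup Property. By Theorem \ref{main}, such a subgroup cannot be obtained from a general separability theorem for convex cocompact subgroups. Our argument does not decide the congruence subgroup problem itself.

Galois conjugation gives us control only over subgroups that come from algebraic subvarieties. This is why $S$ is built from closed surface groups. It is also why we say nothing about the arithmetic lattices in $\PU(2,1)$ defined by division algebras of degree $3$, whose quotients contain no geodesic curves.

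\begin{question}
Is every convex cocompact subgroup of such a division algebra lattice separable? Is every {\em free} convex cocompact subgroup of a lattice in Theorem \ref{main} separable?
\end{question}

\end{document}
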